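\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\proj}{proj}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Wulff inequality for anisotropic minimal submanifolds]{Wulff inequality and the critical exponent for anisotropic minimal submanifolds}
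\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we prove a Wulff inequality for $n$-dimensional submanifolds and varifolds in $\R^{n+m}$ whose area and boundary are both measured anisotropically. The inequality is asymptotically sharp as $n\to\infty$, for fixed codimension and ellipticity and for Wulff shapes of subexponential eccentricity. We also answer a question of De Philippis, Gennaioli, Pigati and Rindler on the weak integrability of the multiplicity at the critical exponent $\frac{n}{n-1}$. The critical estimate holds once $n$ is large compared with the codimension and the ellipticity constant, and without such a restriction it fails in every dimension $n\geq 2$.
\end{abstract}
\maketitle

\section{Introduction}
A classical problem in geometry asks whether minimal submanifolds obey the isoperimetric inequality of flat space. Carleman \cite{Car} proved this for minimal disks and Almgren \cite{Alm} for area minimizers. Allard \cite{All} and Michael and Simon \cite{MS} obtained the inequality in general, with a mean curvature term and a non-optimal constant. Using the ABP method, Brendle \cite{Bre} found the optimal constant in codimension at most two, and Han and Xu \cite{HX} extended his result to codimension at most four.

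In flat space the inequality has an anisotropic form. Let $\W$ be a convex body and $\Phi$ its support function. Wulff's theorem states that $\W$ minimizes $P_\Phi(\Omega)=\int_{\partial\Omega}\Phi(\eta)$ among sets of the same volume, where $\eta$ is the outer unit normal (see \cite{Tay}). Du, Yi and Zhao \cite{DYZ} studied the same energy on submanifolds, with $\eta$ the conormal. For $\W\subset\R^{n+m}$, let $W^*$ be an $n$-dimensional orthogonal projection of $\W$ of least volume.

\begin{conjecture}[\cite{DYZ}]\label{conj}
Every compact $n$-dimensional minimal submanifold $\Sigma\subset\R^{n+m}$ satisfies
$P_\Phi(\Sigma)\geq n|W^*|^{\frac1n}|\Sigma|^{\frac{n-1}{n}}$.
\end{conjecture}

For $m\leq2$ they proved this for ellipsoids and for certain long bodies, and up to the factor $(n+m)^{-1/2}$ for all centrally symmetric bodies.

In this paper the area of $\Sigma$ is anisotropic as well. Throughout, $n\geq2$, $m\geq1$ and $N=n+m$. Given a positive $C^1$ integrand $\Psi$ on the Grassmannian of $n$-planes in $\R^N$, put $\Psi(\Sigma)=\int_\Sigma\Psi(T_x\Sigma)\,d\HH^n$. The first variation of this energy along a vector field $v$ is
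\begin{equation}\label{firstvar}
 \int_\Sigma \tr(\Pi_{T_x\Sigma}\nabla v)\,\Psi(T_x\Sigma)\,d\HH^n,\qquad (\nabla v)_{ij}=\partial_jv_i,
\end{equation}
where $\Pi_T$ is a projection onto $T$ determined by $\Psi$, in general an oblique one \cite[Lemma A.2]{DDG}. The monotonicity formula and Brendle's argument both use the orthogonality of $\Pi_T$, and even a non-sharp isoperimetric inequality was obtained only recently. De Philippis and Pigati \cite{DP} treated surfaces in $\R^3$ with $\Psi$ close to the area. Building on work of Gennaioli and Rindler \cite{GR}, Firester and Tsiamis \cite{FT} treated all dimensions, for integrands close to the area and for convex integrands in codimension one. De Philippis, Gennaioli, Pigati and Rindler \cite{DGPR} then covered every integrand with the condition (AC1): all averages of the matrices $\Pi_T$ have rank at least $n$. The constants in these results have an unspecified dependence on the dimension, and are not compared with the Wulff constant.

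We work in the following version of the setting of \cite{DGPR}. For a matrix $Q$, we write $|Q|$ for its Hilbert--Schmidt norm and $\sigma_n(Q)$ for its $n$-th largest singular value.

\begin{definition}\label{def}
Let $\Lambda\geq1$. A compact convex set $\K$ of $N\times N$ matrices is \emph{$\Lambda$-elliptic} if
\begin{equation}\label{elliptic}
 \tr Q=n,\qquad |I-Q|^2\leq m\Lambda^2,\qquad \sigma_n(Q)\geq\Lambda^{-1}\qquad\text{for all }Q\in\K .
\end{equation}
A \emph{$\Lambda$-elliptic stress measure} is a nonzero finite positive measure $\mu$ with compact support in $\R^N$, together with a Borel map $\Pi$ into such a set $\K$, for which there is a finite $\R^N$-valued measure $\nu$ with
\begin{equation}\label{force}
 \int\tr(\Pi\nabla v)\,d\mu=\int v\cdot d\nu\qquad\text{for all }v\in C^1(\R^N;\R^N).
\end{equation}
Its \emph{$\Phi$-perimeter} is $P_\Phi(\mu)=\int\Phi\big(\frac{d\nu}{d|\nu|}\big)\,d|\nu|$.
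\end{definition}

We call $\Psi$ $\Lambda$-elliptic if the convex hull of the $\Pi_T$ is. By compactness, this holds for some $\Lambda$ exactly when $\Psi$ satisfies (AC1). For the area one can take $\Lambda=m+1$. If $\Psi$ is $\Lambda$-elliptic, every compactly supported varifold with finite $\Psi$-first variation gives a $\Lambda$-elliptic stress measure. For a $\Psi$-minimal submanifold with boundary we have $\mu=\Psi(T_x\Sigma)\HH^n|_\Sigma$, and $P_\Phi(\mu)$ equals
\[
 P_\Phi(\Sigma)=\int_{\partial\Sigma}\Psi(T_x\Sigma)\,\Phi(\Pi_{T_x\Sigma}^\top\eta).
\]
For $\Psi\equiv1$ this is the perimeter in Conjecture \ref{conj}. Our first result is the following.

\begin{theorem}\label{thm:wulff}
Let $\W\subset\R^N$ be a convex body lying between two concentric balls whose radii have ratio $D\geq 1$, and let $\Phi$ be its support function. Let $\mu=\theta\HH^n|_S$ be a $\Lambda$-elliptic stress measure, where $S$ is countably $n$-rectifiable and $\HH^n(S)<\infty$. Then
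\begin{equation}\label{wulff}
 P_\Phi(\mu)\geq c\,n|W^*|^{\frac1n}\frac{\mu(\R^N)}{\HH^n(S)^{\frac1n}},
 \qquad c=\exp\Big(-\frac{Cm}{n}\big(\Lambda^4\log N+\Lambda^2\log D\big)\Big),
\end{equation}
where $C$ is an absolute constant. In particular, if $\Psi$ is $\Lambda$-elliptic and $\Sigma$ is a compact $\Psi$-minimal submanifold, then
$P_\Phi(\Sigma)\geq c\,n|W^*|^{\frac1n}\Psi(\Sigma)|\Sigma|^{-\frac1n}$.
\end{theorem}

\begin{remark}\label{rem:sharp}
For every such $\Psi$ and $\W$, flat examples show that $c$ cannot exceed $(\Lambda ND)^{Cm/n}$ (see Remark \ref{rem:flat}). Hence, if $m$ and $\Lambda$ are fixed and $\log D=o(n)$, the optimal value of $c$ tends to $1$ as $n\to\infty$. In this sense the inequality of Conjecture \ref{conj} holds asymptotically for all elliptic integrands. For the area itself, this asymptotic statement can be deduced from the ABP estimate of \cite{DYZ}; the content of the theorem is the anisotropic case.
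\end{remark}

For hypersurfaces, one body can serve for both energies. Let $\W\subset\R^{n+1}$ be centrally symmetric, with $\Phi$ of class $C^2$ away from $0$. For a hypersurface with unit normal $\nn$, let $\Psi=\Phi(\nn)$, and let $H_\Phi=\dv_\Sigma\big(\nabla\Phi(\nn)\big)$ be the anisotropic mean curvature.

\begin{corollary}\label{cor:norm}
Let $d$ be the Banach--Mazur distance from $\W$ to the Euclidean ball. Every compact smooth hypersurface $\Sigma\subset\R^{n+1}$, with or without boundary, satisfies
\begin{equation}\label{normineq}
 P_\Phi(\Sigma)+\int_\Sigma|H_\Phi|\,\Phi(\nn)\geq (n+1)^{-\frac{Cd^4}{n}}\,n|\W|^{\frac1n}\Big(\int_\Sigma\Phi(\nn)\Big)^{\frac{n-1}{n}} .
\end{equation}
\end{corollary}

The factor tends to $1$ when $d^4=o(n/\log n)$. If $\partial\W$ is smooth, then taking $\Sigma=\partial\W$ shows that it cannot exceed $(n+1)^{1/n}$.

We next turn to the critical exponent. For the area, the first variation of a rectifiable varifold controls its multiplicity $\theta$ in $L^{n/(n-1)}$. For stress measures, it is proved in \cite{DGPR} that $\mu(\R^N)$ and $|\nu|(\R^N)$ control $\theta$ in $L^{p,\infty}$ for some $p>1$. The authors leave open whether $p=\frac n{n-1}$ can be reached. We show that the answer depends on the size of $\Lambda$ compared with $n$.

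\begin{theorem}\label{thm:critical}
There is an absolute constant $C_0$ with the following property. Suppose that $n\geq C_0m\Lambda^4\log N$. Let $\mu$ be a $\Lambda$-elliptic stress measure, and suppose that $\mu\geq\theta\HH^n|_S$, where $S$ is countably $n$-rectifiable and $\theta\geq0$. Then
\begin{equation}\label{critical}
 \sup_{t>0}\;t\,\HH^n\big(\{x\in S:\theta(x)>t\}\big)^{\frac{n-1}{n}}\leq C(N)\,|\nu|(\R^N).
\end{equation}
\end{theorem}

\begin{theorem}\label{thm:counter}
Let $n\geq2$, $m=1$ and $\Lambda=7n$. There are rectifiable $\Lambda$-elliptic stress measures $\mu_k=\theta_k\HH^n|_{S_k}$, all with the same set $\K$, such that
\[
 \mu_k(\R^N)=1,\qquad|\nu_k|(\R^N)\leq2n,\qquad\|\theta_k\|_{L^{\frac n{n-1},\infty}(\HH^n|_{S_k})}\to\infty .
\]
\end{theorem}

Thus, in codimension one, the critical estimate holds for $\Lambda$ up to a constant times $(n/\log n)^{1/4}$, and it fails for $\Lambda\geq7n$.

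Our proofs follow the entropy of $\mu$ along the heat flow. This scheme, Lemma \ref{lem:ibp} and the estimate \eqref{qv} are taken from \cite{DGPR}, which builds on \cite{GR}. The main new step is to freeze the stress at a time $N$ times larger than the current one. This replaces a loss of order $N$ in the entropy by a loss of order $\log N$. Both positive results depend on that loss being smaller than $n$. At large scales we compare $\mu$ with $\W$ by the coupling that Lehec \cite{Leh} used to prove functional inequalities in flat space.

\begin{remark}
We do not obtain the exact constant in any fixed dimension, and the factor $c$ is useful only when $m$ and $\Lambda$ are small comp ared with $n$. It would be interesting to remove the dependence on $d$ in \eqref{normineq}, and to prove \eqref{critical} with the strong $L^{n/(n-1)}$ norm. The examples in Theorem \ref{thm:counter} belong to the general class of \cite{DGPR}; we do not know whether a convex integrand can produce such examples.
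\end{remark}

Section 2 collects the basic estimates. Theorem \ref{thm:wulff} and Corollary \ref{cor:norm} are proved in Section 3, Theorem \ref{thm:critical} in Section 4, and Theorem \ref{thm:counter} in Section 5.

\section{Basic Convex Geometry and Heat Flow Estimates}
We write $B^N$ for the closed unit ball and $\omega_m=|B^m|$. Unless stated otherwise, $C$ denotes an absolute constant. We put $\kappa=m\Lambda^2$. By \eqref{elliptic}, every $Q\in\K$ satisfies
\begin{equation}\label{norms}
 \|Q\|_{\mathrm{op}}\leq2\sqrt\kappa,\qquad|Q|\leq2\Lambda\sqrt N .
\end{equation}
Testing \eqref{force} with constant fields and with $v(x)=x$ gives
\begin{equation}\label{virial}
 \int d\nu=0,\qquad\int x\cdot d\nu=n\mu(\R^N).
\end{equation}
In particular $\nu\neq0$, and $P_\Phi(\mu)$ does not change when $\W$ is translated. The push-forward of $\mu$ under $x\mapsto tx$ has the same mass as $\mu$, and its $\Phi$-perimeter is $P_\Phi(\mu)/t$.

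\begin{lemma}\label{lem:proj}
If $B^N\subset\W\subset DB^N$, then every $n$-plane $P$ satisfies
\[
 \frac{|\W|}{\omega_mD^m}\leq|\proj_P\W|\leq\frac{eN^m|\W|}{\omega_m}.
\]
\end{lemma}
\begin{proof}
The first inequality is Fubini's theorem. For the second, note that $\W\supset(1-\frac1N)\W+\frac1NB^N$. So the fibre of $\W$ over each point of $(1-\frac1N)\proj_P\W$ contains an $m$-ball of radius $\frac1N$. Finally $(1-\frac1N)^n\geq\frac1e$.
\end{proof}

\begin{lemma}\label{lem:norm}
Let $m=1$, and let $\W$ be centrally symmetric with $B^N\subset\W\subset dB^N$ and $\Phi$ of class $C^1$ away from $0$. Then the integrand $\Psi=\Phi(\nn)$ is $5d$-elliptic.
\end{lemma}
\begin{proof}
Here $I-\Pi_T=wz^\top$, where $w=\nabla\Phi(\nn)\in\W$ and $z=\nn/\Phi(\nn)$. We have $\Phi(z)=z\cdot w=1$ and $|w||z|\leq d$. This gives the first two conditions in \eqref{elliptic}.

Let $Q=I-\sum_ic_iw_iz_i^\top$ be a convex combination of these projections, and let $\sigma=\sigma_n(Q)$. There is a two-dimensional subspace $V$ on which $|Qv|\leq\sigma|v|$. In the norm with unit ball $\W$, this gives $\|Qv\|\leq\sigma d\|v\|$ on $V$. By the Kadec--Snobar theorem \cite{KS}, a $k$-dimensional subspace of a normed space is the range of a projection of norm at most $\sqrt k$. Let $\pi$ be such a projection onto $V$. Then
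\[
 2=\tr(\pi Q|_V)+\sum_ic_i\,z_i\cdot\pi w_i\leq2\sqrt2\,\sigma d+\sqrt2 ,
\]
so $\sigma\geq\frac1{5d}$.
\end{proof}

We now fix a $\Lambda$-elliptic stress measure $\mu$. Let $\gamma_s$ be the centered Gaussian density with covariance $sI$, and define
\[
 \rho_s=\mu*\gamma_s,\qquad Q_s=\frac{(\Pi\mu)*\gamma_s}{\rho_s}\in\K,\qquad b_s=\frac{\nu*\gamma_s}{\rho_s}.
\]
Let $\mu_0$ be a probability measure with $\mu_0\leq A\mu$ for a constant $A$, and put
\[
 f_s=\mu_0*\gamma_s,\qquad p_s=-\nabla\log f_s,\qquad u_s=\nabla\log\frac{f_s}{\rho_s}.
\]
Let $X$ have law $\mu_0$ and let $B_s$ be an independent Brownian motion. Then $Y_s=X+B_s$ has density $f_s$. Inside an expectation, a function attached to the time $s$ is evaluated at $Y_s$. We set
\[
 h(s)=-\E\log f_s,\qquad L(s)=\E\log\frac{A\rho_s}{f_s}\geq0,\qquad \eps(s)=\E\min\{1,\sqrt s\,|b_s|\}.
\]
Since $\mu$ has compact support, $Q_s,b_s,p_s,u_s$ and their derivatives grow at most polynomially, while $f_s$ has Gaussian decay. This justifies the integrations by parts below. The heat equation gives
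\begin{equation}\label{entropy}
 h'(s)=\tfrac12\E|p_s|^2,\qquad L'(s)=\tfrac12\E|u_s|^2 .
\end{equation}
Differentiating the Gaussian kernel gives
\begin{equation}\label{score}
 p_s(Y_s)=\frac{\E[B_s\mid Y_s]}{s},\qquad \nabla p_s(Y_s)=\frac Is-\frac{\operatorname{Cov}(X\mid Y_s)}{s^2}\leq\frac Is .
\end{equation}
Since $f_s\leq A\rho_s$, we also have
\begin{equation}\label{epsbound}
 \eps(s)\leq A\sqrt s\,|\nu|(\R^N).
\end{equation}

For a vector field $v$, let $\dv_fv=\dv v-v\cdot p_s$, so that $\E\dv_fv=0$. For a matrix field $M$, let $\Div M$ and $\Div_fM=\Div M-M^\top p_s$ be the vectors obtained by applying $\dv$ and $\dv_f$ to the columns of $M$. Note that $|\Div M|^2\leq N|\nabla M|^2$. By \eqref{force}, $\Div(\rho_sQ_s)=-\rho_sb_s$, which is the same as
\begin{equation}\label{equation}
 \Div_fQ_s=-b_s+Q_s^\top u_s .
\end{equation}

\begin{lemma}\label{lem:ibp}
Let $M$ be a smooth matrix field that grows at most polynomially together with its derivatives. Then
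\begin{align}
 \E|\Div_fM|^2&\leq\E|\nabla M|^2+s^{-1}\E|M|^2,\label{ibp1}\\
 \E\tr(M^\top\nabla p_s\,M)&\leq\E|\Div_fM|^2+\E|\nabla M|^2.\label{ibp2}
\end{align}
\end{lemma}
\begin{proof}
For a vector field $v$ we have
\[
 v\cdot\nabla\dv_fv=\dv_f(\nabla_vv)-\tr\big((\nabla v)^2\big)-v\cdot(\nabla p_s)v .
\]
Since $\E(\dv_fv)^2=-\E[v\cdot\nabla\dv_fv]$, it follows that
\[
 \E(\dv_fv)^2=\E\tr\big((\nabla v)^2\big)+\E\big[v\cdot(\nabla p_s)v\big].
\]
Sum over the columns of $M$, and use $|\tr((\nabla v)^2)|\leq|\nabla v|^2$ and \eqref{score}.
\end{proof}

The frozen stress and the dissipation are defined by
\[
 \widetilde Q_s=Q_{Ns}*\gamma_{(N-1)s}\in\K,\qquad q(s)=\E|\nabla Q_s|^2+\kappa\,\E|u_s|^2 .
\]

\begin{lemma}\label{lem:qv}
For all $s,\tau>0$,
\begin{gather}
 \int_0^\tau q\leq10\kappa\,(1+L(\tau)),\label{qv}\\
 \E|\nabla\widetilde Q_s|^2\leq q(Ns),\qquad \E|Q_s-\widetilde Q_s|^2\leq3\int_s^{Ns}q .\label{frozen}
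\end{gather}
\end{lemma}
\begin{proof}
Both $\rho_t$ and $\rho_tQ_t$ solve the heat equation. Hence, entry by entry,
\[
 (\partial_t+\tfrac12\Delta)Q_t=\dv_f\nabla Q_t-\nabla_{u_t}Q_t .
\]
Let $G_t$ be a bounded matrix field with $(\partial_t+\frac12\Delta)G_t=0$. Using $\frac d{dt}\E\varphi_t=\E(\partial_t+\frac12\Delta)\varphi_t$ and integrating by parts, we find
\begin{equation}\label{master}
 \frac d{dt}\E|Q_t-G_t|^2=-\E|\nabla Q_t|^2+\E|\nabla G_t|^2-2\E\langle Q_t-G_t,\nabla_{u_t}Q_t\rangle .
\end{equation}

First take $G_t=I$. The last term is at most $\frac12\E|\nabla Q_t|^2+2\kappa\E|u_t|^2$. Integrating gives
\[
 \int_0^\tau\E|\nabla Q_t|^2\leq2\kappa+4\kappa\int_0^\tau\E|u_t|^2 .
\]
By \eqref{entropy} we have $\int_0^\tau\E|u_t|^2\leq2L(\tau)$, and \eqref{qv} follows.

Next take $G_t=Q_{Ns}*\gamma_{Ns-t}$ for $s\leq t\leq Ns$. Then $|Q_t-G_t|\leq2\sqrt\kappa$, so the right side of \eqref{master} is at least $-3q(t)$. Since $G_{Ns}=Q_{Ns}$ and $G_s=\widetilde Q_s$, this proves the second inequality in \eqref{frozen}. The first is Jensen's inequality, because $\nabla\widetilde Q_s(Y_s)=\E[\nabla Q_{Ns}(Y_{Ns})\mid Y_s]$.
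\end{proof}

\section{Proof of Theorem \ref{thm:wulff}}
We bound the entropy $h(r)$ from above in terms of the area, and from below in terms of the perimeter. Call a compact set $E\subset\R^N$ \emph{elementary} if it is a Lipschitz image of a bounded subset of $\R^n$. Finite unions and compact subsets of elementary sets are elementary. Every countably $n$-rectifiable Borel set is exhausted by elementary subsets up to an $\HH^n$-null set. For an elementary set $E$, by \cite[3.2.39]{Fed},
\begin{equation}\label{minkowski}
 \lim_{t\to0}\frac{|\{y:\dist(y,E)<t\}|}{\omega_mt^m}=\HH^n(E).
\end{equation}

\begin{proposition}\label{prop:small}
Suppose that $\mu_0$ is supported in an elementary set $E$. There is an absolute constant $C_1$ such that, for all $r>0$,
\begin{multline}\label{small}
 h(r)\leq\log\HH^n(E)+\frac m2\log r\\
 +C_1m\Lambda^4\Big((1+L(Nr))\log N+N\int_0^r\sqrt{\eps(s)}\,\frac{ds}s\Big).
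\end{multline}
\end{proposition}

\begin{proof}
Put
\[
 q^*(s)=q(s)+Nq(Ns)+\frac1s\int_s^{Ns}q .
\]
By Fubini's theorem and \eqref{qv},
\begin{equation}\label{qstar}
 \int_0^rq^*\leq(2+\log N)\int_0^{Nr}q\leq C\kappa\,(1+L(Nr))\log N .
\end{equation}
In the first two steps we fix $s$ and drop it from the notation.

\emph{Step 1: the directions controlled by the equation.} By \eqref{equation},
\[
 \widetilde Q^\top p=\Div\widetilde Q-\Div_f\widetilde Q=b+J,\qquad J:=\Div\widetilde Q+\Div_f(Q-\widetilde Q)-Q^\top u .
\]
We estimate the three terms of $J$ by \eqref{frozen}, \eqref{ibp1} and \eqref{norms}:
\begin{gather*}
 \E|\Div\widetilde Q|^2\leq Nq(Ns),\qquad \E|Q^\top u|^2\leq4q(s),\\
 \E|\Div_f(Q-\widetilde Q)|^2\leq2q(s)+2q(Ns)+\frac3s\int_s^{Ns}q .
\end{gather*}
Thus $\E|J|^2\leq Cq^*(s)$. We also have $|\widetilde Q^\top p|\leq2\sqrt\kappa|p|$, and therefore
\[
 |\widetilde Q^\top p|\leq|J|+\min\{|b|,2\sqrt\kappa|p|\}.
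\]
Considering the cases $\sqrt s|b|\leq1$ and $\sqrt s|b|>1$, we see that
\[
 s\min\{|b|,2\sqrt\kappa|p|\}^2\leq\min\{1,\sqrt s|b|\}\,(1+4\kappa s|p|^2).
\]
By \eqref{score}, $s^2\E|p|^4\leq N(N+2)$. The Cauchy--Schwarz inequality now gives
\begin{equation}\label{tangential}
 \E|\widetilde Q^\top p|^2\leq Cq^*(s)+\frac{C\kappa N\sqrt{\eps(s)}}s .
\end{equation}

\emph{Step 2: the remaining $m$ directions.} Choose a smooth even function $\phi:\R\to[0,1]$ with $\phi(0)=0$, $|\phi'|\leq2\Lambda$, and $\phi(t)=1$ for $|t|\geq\Lambda^{-1}$. Define the symmetric matrix field $\chi=\phi\big((\widetilde Q\widetilde Q^\top)^{1/2}\big)$. It is the upper left block of $\phi$ applied to the symmetric matrix $\left(\begin{smallmatrix}0&\widetilde Q\\ \widetilde Q^\top&0\end{smallmatrix}\right)$. On symmetric matrices, $\phi$ is smooth and is $2\Lambda$-Lipschitz for the Hilbert--Schmidt norm. Using also $\sigma_n(\widetilde Q)\geq\Lambda^{-1}$, we obtain
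\[
 0\leq\chi\leq I,\qquad\tr(I-\chi^2)\leq m,\qquad|\chi p|\leq2\Lambda|\widetilde Q^\top p|,\qquad|\nabla\chi|\leq3\Lambda|\nabla\widetilde Q| .
\]
Since $\E|p|^2=\E\tr\nabla p$, it follows from \eqref{score} and \eqref{ibp2} that
\begin{align*}
 \E|p|^2&=\E\tr\big((I-\chi^2)\nabla p\big)+\E\tr(\chi\,\nabla p\,\chi)\\
 &\leq\frac ms+2\E|\chi p|^2+(2N+1)\E|\nabla\chi|^2 .
\end{align*}
By \eqref{tangential} and \eqref{frozen}, we conclude that
\begin{equation}\label{fisher}
 2h'(s)=\E|p_s|^2\leq\frac ms+C\Lambda^2q^*(s)+\frac{C\Lambda^2\kappa N\sqrt{\eps(s)}}s .
\end{equation}

\emph{Step 3: the limit $s\to0$.} Let $I(t)=\int e^{-\dist(y,E)^2/2t}\,dy$. By \eqref{minkowski} and the layer cake formula, $(2\pi t)^{-m/2}I(t)\to\HH^n(E)$ as $t\to0$. The relative entropy of $f_s$ with respect to $e^{-\dist(\cdot,E)^2/2Ns}/I(Ns)$ is nonnegative, so
\[
 h(s)\leq\log I(Ns)+\frac{\E|B_s|^2}{2Ns}=\log I(Ns)+\frac12 .
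\]
Hence
\[
 \limsup_{s\to0}\Big(h(s)-\frac m2\log s\Big)\leq\log\HH^n(E)+\frac m2\log(2\pi N)+\frac12 .
\]
Integrate \eqref{fisher} from $s$ to $r$, use \eqref{qstar}, and let $s\to0$. This proves \eqref{small}.
\end{proof}

\begin{proposition}\label{prop:large}
Suppose that $\mu_0=\mu$ is a probability measure and that $B^N\subset\W\subset DB^N$. Then, for $0<r\leq1$,
\begin{equation}\label{large}
 P_\Phi(\mu)+h(r)\geq n+\log|\W|-C\kappa\log\frac{ND\Lambda}{r}.
\end{equation}
\end{proposition}

\begin{proof}
Let $R=4ND\sqrt\kappa$. We first assume that $\mu$ is supported in a ball of radius $R$, which we may center at the origin. Put $\tau=(N\Lambda R)^2$.

By \eqref{force}, $b_s(Y_s)=s^{-1}\E[\Pi(X)^\top B_s\mid Y_s]$. Together with \eqref{score}, \eqref{elliptic} and \eqref{norms}, this gives
\begin{equation}\label{bbounds}
 \E|b_s|^2\leq\frac{4N\Lambda^2}s,\qquad\E|p_s-b_s|^2\leq\frac\kappa s .
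\end{equation}
Let $\xi$ be uniformly distributed in $\W$ and independent of $(X,B)$, and fix $r'\in(0,r)$. For $s\geq r$, let $\hat\rho_s$ be the density of $\xi+B_{s-r'}$, let $\hat h(s)$ be its entropy, and put $\hat p_s=-\nabla\log\hat\rho_s$.

We run both heat flows backward with the same noise. Take a new Brownian motion $\beta$, write $s=\tau-t$, and solve for $0\leq t\leq\tau-r$
\begin{align*}
 dZ_t&=-p_s(Z_t)\,dt+d\beta_t,& Z_0&=X+B_\tau,\\
 d\hat Z_t&=-\hat p_s(\hat Z_t)\,dt+d\beta_t,&\hat Z_0&=\xi+B_{\tau-r'} .
\end{align*}
The drifts are globally Lipschitz by \eqref{score}. By the Fokker--Planck equation, $Z_t$ has density $\rho_s$ and $\hat Z_t$ has density $\hat\rho_s$. Since $\partial_sb_s=\frac12\Delta b_s-\nabla_{p_s}b_s$, It\^o's formula shows that $b_s(Z_t)$ is a square integrable martingale. The difference $\hat Z_t-Z_t$ has finite variation. Writing $t_1=\tau-r$, we therefore have
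\begin{multline}\label{coupling}
 \E\big[b_r(Z_{t_1})\cdot(\hat Z_{t_1}-Z_{t_1})\big]=\E\big[b_\tau(Z_0)\cdot(\hat Z_0-Z_0)\big]\\
 +\int_0^{t_1}\E\big[b_s(Z_t)\cdot(p_s(Z_t)-\hat p_s(\hat Z_t))\big]\,dt .
\end{multline}

We estimate the three terms in turn. By \eqref{virial}, $\E[b_r(Z_{t_1})\cdot Z_{t_1}]=n$. By Jensen's inequality, $\E\Phi(b_r)\leq P_\Phi(\mu)$. Moreover $b\cdot y\leq\Phi(b)+|b|\dist(y,\W)$ for all $b,y\in\R^N$, and $\E\dist(\hat Z_{t_1},\W)^2\leq N(r-r')$. So the left side of \eqref{coupling} is at most $P_\Phi(\mu)-n+o(1)$ as $r'\uparrow r$.

By \eqref{bbounds}, the first term on the right has absolute value at most
\[
 2\Lambda\sqrt{N/\tau}\,(2R+\sqrt N)\leq5 .
\]
For the last term we use $2b\cdot(p-\hat p)\geq|p|^2-|\hat p|^2-|p-b|^2$. By \eqref{entropy} and \eqref{bbounds}, that term is at least
\[
 \big(h(\tau)-h(r)\big)-\big(\hat h(\tau)-\hat h(r)\big)-\frac\kappa2\log\frac\tau r .
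\]
Convolution increases entropy, so $h(\tau)\geq\frac N2\log(2\pi e\tau)$ and $\hat h(r)\geq\log|\W|$. Gaussians maximize entropy for a given second moment, so
\[
 \hat h(\tau)\leq\frac N2\log\Big(2\pi e\Big(\tau+\frac{D^2}N\Big)\Big)\leq h(\tau)+1 .
\]
Letting $r'\uparrow r$, we obtain
\begin{equation}\label{localized}
 P_\Phi(\mu)+h(r)\geq n+\log|\W|-6-\frac\kappa2\log\frac\tau r .
\end{equation}

It remains to remove the assumption on the support. Choose a smooth probability density $\varphi$ supported in $RB^N$ with $\int|\nabla\varphi|\leq2N/R$; a smoothing of a multiple of $(R-|x|)_+$ will do. For $z\in\R^N$ let $\mu^z=\varphi(\cdot-z)\mu$, with mass $a(z)$. Then $\mu=\int\mu^z\,dz$, and $\mu^z$ satisfies \eqref{force} with
\[
 \nu^z=\varphi(\cdot-z)\,\nu-\Pi^\top\nabla\varphi(\cdot-z)\,\mu .
\]
By \eqref{norms} and the choice of $R$,
\[
 \int P_\Phi(\mu^z)\,dz\leq P_\Phi(\mu)+\frac{4ND\sqrt\kappa}{R}=P_\Phi(\mu)+1 .
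\]
Apply \eqref{localized} to $\mu^z/a(z)$ whenever $a(z)>0$, and integrate against $a(z)\,dz$. Since entropy is concave, \eqref{large} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:wulff}]
After translating and scaling $\W$, we may assume that $B^N\subset\W\subset DB^N$. After multiplying $\mu$ by a constant and dilating, we may also assume that $\mu(\R^N)=1$ and $P_\Phi(\mu)=n$. Then $|\nu|(\R^N)\leq n$. Take $r=(\Lambda N)^{-16}$.

Choose elementary sets $E_k\subset S$ with $\frac12\leq\mu(E_k)\to1$. We apply Proposition \ref{prop:small} with $\mu_0=\mu|_{E_k}/\mu(E_k)$ and $A=2$. Since $\rho_s$ is a probability density, Jensen's inequality gives $L\leq\log2$. By \eqref{epsbound},
\[
 m\Lambda^4N\int_0^r\sqrt{\eps(s)}\,\frac{ds}s\leq4m\Lambda^4N\sqrt{2n}\;r^{1/4}\leq C .
\]
As $k\to\infty$, the entropy of $f_r$ converges to that of $\rho_r$ by dominated convergence. Hence
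\[
 -\int\rho_r\log\rho_r\leq\log\HH^n(S)+Cm\Lambda^4\log N .
\]
Combining this with Proposition \ref{prop:large}, we get
\[
 \log\HH^n(S)\geq\log|\W|-Cm\big(\Lambda^4\log N+\Lambda^2\log D\big).
\]
By Lemma \ref{lem:proj} and $\omega_m\geq N^{-m}$, we have $|W^*|\leq eN^{2m}|\W|$. This proves \eqref{wulff}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:norm}]
The left side of \eqref{normineq} is the $\Phi$-perimeter of $\mu=\Phi(\nn)\HH^n|_\Sigma$. Equivalently, it is the supremum of \eqref{firstvar} over fields with values in $\W$. If a linear map is applied to both $\Sigma$ and $\W$, both sides of \eqref{normineq} are multiplied by the absolute value of its determinant. So we may assume that $B^N\subset\W\subset dB^N$. Then $|\Sigma|\leq\mu(\R^N)$, and $|W^*|\geq|\W|/(2d)$ by Lemma \ref{lem:proj}. Now apply Lemma \ref{lem:norm} and Theorem \ref{thm:wulff} with $D=d$.
\end{proof}

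\begin{remark}\label{rem:flat}
To verify Remark \ref{rem:sharp}, fix an $n$-plane $T$ and let $\Sigma=\Pi_T\W\subset T$. The support function of $\Sigma$ in $T$ is $\eta\mapsto\Phi(\Pi_T^\top\eta)$. Hence $P_\Phi(\Sigma)=n\Psi(\Sigma)$, and \eqref{wulff} forces $c^n\leq|\Sigma|/|W^*|$. Let $P=(\ker\Pi_T)^\perp$, so that $\Sigma=\Pi_T(\proj_P\W)$. The map $\Pi_T$ is the identity on $P\cap T$, which has codimension at most $m$ in $P$. So its Jacobian on $P$ is at most $(2\sqrt\kappa)^m$. Lemma \ref{lem:proj} then gives $|\Sigma|\leq e(2\sqrt\kappa ND)^m|W^*|$.
\end{remark}

\section{Proof of Theorem \ref{thm:critical}}
Take $C_0=2C_1$, where we may assume $C_1\geq1$. Then $\Lambda\leq n$ and
\begin{equation}\label{room}
 C_1m\Lambda^4\log N\leq n-1 .
\end{equation}
In this section $C$ may depend on $N$. We follow each point up to the first scale at which $\nu$ becomes significant near it. A large scale gains in \eqref{small} with the coefficient $n$, and loses only with the coefficient in \eqref{room}.

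We use the following parabolic Harnack inequality. If $\lambda$ is a positive measure, $\lambda_t=\lambda*\gamma_t$ and $0<t<t'$, then
\begin{equation}\label{harnack}
 \lambda_t(y)\leq\Big(\frac{t'}t\Big)^{\frac N2}\exp\Big(\frac{|y-y'|^2}{2(t'-t)}\Big)\,\lambda_{t'}(y').
\end{equation}
It follows from $\frac{|y'-x|^2}{t'}\leq\frac{|y-x|^2}t+\frac{|y-y'|^2}{t'-t}$.

\begin{proposition}\label{prop:trace}
Under \eqref{room}, every elementary set $E$ satisfies
\[
 \mu(E)\leq C\,\HH^n(E)^{\frac1n}\,|\nu|(\R^N).
\]
\end{proposition}

\begin{proof}
We may assume that $\mu(E)>0$. After multiplying $\mu$ by a constant and dilating, we may assume that $\mu(E)=1$ and that $\lambda:=|\nu|$ is a probability measure. We must show that $\log\HH^n(E)\geq-C$.

Let $s_i=2^i$, and let $K=K(N)$ be a large constant to be chosen below. For $x\in E$, let $j(x)$ be the least integer $i\geq0$ such that
\begin{equation}\label{stop}
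 \rho_{s_i/2}(x)\leq K\sqrt{s_i}\,\lambda_{4s_i}(x).
\end{equation}
Such an integer exists, because $\rho_{s/2}(x)/\lambda_{4s}(x)$ has a finite limit as $s\to\infty$. Since $\sum_{j\geq0}\frac1{2(j+1)^2}<1$, there are an index $j$ and a compact set $E'\subset\{x\in E:j(x)=j\}$ with
\[
 \mu(E')\geq A^{-1},\qquad A:=2(j+1)^2 .
\]
We will apply Proposition \ref{prop:small} to $\mu_0=\mu|_{E'}/\mu(E')$ with $r=\tau/N$, where $\tau=s_j/4$.

\emph{Step 1: the term involving $\eps$.} By \eqref{epsbound}, $\eps(s)\leq\min\{1,A\sqrt s\}$. Hence
\[
 \int_0^1\sqrt{\eps(s)}\,\frac{ds}s\leq C(1+\log A).
\]
Now let $0\leq i<j$ and $s_i\leq s\leq2s_i$. Let $x\in E'$ and $y=x+\sqrt s\,g$ with $g\in\R^N$. By \eqref{harnack},
\[
 \lambda_s(y)\leq2^Ne^{|g|^2/2}\lambda_{4s_i}(x),\qquad\rho_{s_i/2}(x)\leq2^Ne^{|g|^2}\rho_s(y).
\]
Since \eqref{stop} fails for this $i$, we get
\[
 \sqrt s\,|b_s(y)|\leq\frac{\sqrt s\,\lambda_s(y)}{\rho_s(y)}\leq\frac{4^{N+1}e^{2|g|^2}}K .
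\]
Therefore $\eps(s)\leq\E\min\{1,4^{N+1}e^{2|B_1|^2}/K\}$, which tends to $0$ as $K\to\infty$. We fix $K$ so large that $C_1m\Lambda^4N\sqrt{\eps(s)}\leq\frac14$ for all these $s$. Since $r\leq s_j$, we obtain
\begin{equation}\label{forceterm}
 C_1m\Lambda^4N\int_0^r\sqrt{\eps(s)}\,\frac{ds}s\leq\frac14\log s_j+C(1+\log A).
\end{equation}

\emph{Step 2: the term involving $L$.} Almost surely, \eqref{stop} holds at $X$ with $i=j$. Here $s_j/2=2\tau$ and $4s_j=16\tau$. Using \eqref{harnack} twice, we find
\begin{align*}
 \E\log\rho_\tau(Y_\tau)&\leq C+\E\log\rho_{2\tau}(X)\\
 &\leq C+\tfrac12\log s_j+\E\log\lambda_{16\tau}(X)\\
 &\leq C+\tfrac12\log s_j+\E\log\lambda_{32\tau}(Y_{32\tau}).
\end{align*}
Since $\lambda_{32\tau}$ is a probability density, the last expectation is at most $-h(32\tau)\leq-h(\tau)$. Hence
\begin{equation}\label{Lterm}
 L(\tau)=\log A+\E\log\rho_\tau(Y_\tau)+h(\tau)\leq\tfrac12\log s_j+\log A+C .
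\end{equation}

\emph{Step 3: conclusion.} We have $h(r)\geq\frac N2\log(2\pi er)$, and so
\[
 h(r)-\frac m2\log r\geq\frac n2\log s_j-C .
\]
Substituting \eqref{room}, \eqref{forceterm} and \eqref{Lterm} into \eqref{small} gives
\begin{align*}
 \log\HH^n(E')&\geq\Big(\frac n2-\frac{n-1}2-\frac14\Big)\log s_j-C(1+\log A)\\
 &\geq\frac{j\log2}4-C\big(1+\log(j+1)\big).
\end{align*}
The right side is bounded below independently of $j$, and $E'\subset E$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:critical}]
Let $E\subset\{x\in S:\theta(x)>t\}$ be elementary. Then $\HH^n(E)<\infty$ and $t\HH^n(E)\leq\mu(E)$. Proposition \ref{prop:trace} gives $t\HH^n(E)^{\frac{n-1}n}\leq C|\nu|(\R^N)$. Taking the supremum over $E$ proves \eqref{critical}.
\end{proof}

\section{Proof of Theorem \ref{thm:counter}}
We construct networks in the plane and multiply them by a cube. An \emph{edge} is a triple $(a,\ell,F)$ of vectors in $\R^2$ with $F\cdot\ell>0$. We attach to it the uniform measure of mass $F\cdot\ell$ on the segment from $a$ to $a+\ell$, and the matrix
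\[
 \Pi=\frac{\ell F^\top}{F\cdot\ell},\qquad\tr\Pi=1,\qquad|\Pi|=\frac{|F||\ell|}{F\cdot\ell}.
\]
For this measure, the left side of \eqref{force} equals $F\cdot(v(a+\ell)-v(a))$. We call the edge \emph{taut} if $\ell$ is a positive multiple of $F$. A taut edge has $|\Pi|=1$ and density $|F|$.

\begin{lemma}\label{lem:split}
A taut edge of mass $M$ and density $|F|$ can be replaced by four edges, without changing the total mass or the measure $\nu$, so that the following holds. Two of the new edges are taut, with density $3|F|$ and combined mass $(1-\frac1n)M$. The other two have $|\Pi|\leq7n$.
\end{lemma}
\begin{proof}
Let $F^\perp$ be the rotation of $F$ by a right angle, and put
\[
 F_\pm=\frac12F\pm\frac{\sqrt{35}}2F^\perp .
\]
Then $F_++F_-=F$, $|F_\pm|=3|F|$ and $F_\pm\cdot\ell=M/2$. Let $\ell_\pm$ be the positive multiple of $F_\pm$ with $F_\pm\cdot\ell_\pm=(1-\frac1n)M/2$. The new edges are
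\[
 (a,\ell_\pm,F_\pm),\qquad(a+\ell_\pm,\ell-\ell_\pm,F_\pm).
\]
They form two paths from $a$ to $a+\ell$, carrying $F_+$ and $F_-$, so $\nu$ is unchanged. The first two edges are taut and have the stated mass and density. Each of the last two has mass $\frac M{2n}$, and satisfies
\[
 |F_\pm||\ell-\ell_\pm|\leq|F_\pm||\ell|+|F_\pm||\ell_\pm|\leq3M+\frac M2 .
\]
Hence $|\Pi|\leq7n$ on these edges.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:counter}]
Start with the taut edge $(0,e_1,e_1)$. Apply Lemma \ref{lem:split} to it, then to the two new taut edges, and so on, for $k$ generations. We obtain a rectifiable probability measure $\bar\mu_k$ in $\R^2$ whose first variation is $e_1(\delta_{e_1}-\delta_0)$. Where edges overlap, we let $\Pi$ be the corresponding weighted average. Then $\Pi$ takes values in the convex set
\[
 \K_0=\{Q\in\R^{2\times2}:\tr Q=1,\ |Q|\leq7n\}.
\]
The taut edges of the last generation have density $3^k$ and total mass $(1-\frac1n)^k$.

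Let $\mu_k$ be the product of $\bar\mu_k$ with Lebesgue measure on $[0,1]^{n-1}$, equipped with the matrix field $\Pi\oplus I_{n-1}$. Every $Q\in\K_0$ satisfies $|I-Q|=|Q|$ and $\sigma_1(Q)\geq\frac12$. So $\K=\{Q\oplus I_{n-1}:Q\in\K_0\}$ is $7n$-elliptic. We have $\mu_k(\R^N)=1$. The two endpoints of the network and the $2(n-1)$ faces of the cube each contribute at most $1$ to $|\nu_k|(\R^N)$, so $|\nu_k|(\R^N)\leq2n$.

Let $E_k$ be the product of the union of the last taut edges with the cube. Then
\[
 \mu_k(E_k)\geq\Big(1-\frac1n\Big)^k,\qquad\HH^n(E_k)\leq3^{-k}\Big(1-\frac1n\Big)^k .
\]
Consequently
\[
 \frac{\mu_k(E_k)}{\HH^n(E_k)^{\frac1n}}\geq\Big(3\Big(1-\frac1n\Big)^{n-1}\Big)^{\frac kn}\geq\Big(\frac3e\Big)^{\frac kn}\longrightarrow\infty .
\]
By the layer cake formula, the left side is at most $n\|\theta_k\|_{L^{\frac n{n-1},\infty}}$. This completes the proof.
\end{proof}

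\end{document}
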